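\documentclass[leqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\Rdim}{Rdim}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rep}{Rep}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
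\newcommand{\nil}{\mathrm{nil}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\fm}{\mathfrak{m}}

\title[Diagonal dimension in positive characteristic]{The diagonal dimension of smooth varieties in positive characteristic via equivariant K-theory of square-zero extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F08; secondary 14G17, 18G80, 19D55}
\keywords{Derived categories, diagonal dimension, Rouquier dimension, Hochschild homology, equivariant categories, algebraic K-theory.}

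\begin{document}

\begin{abstract}
Let $X$ be a smooth variety of dimension $n$ over a perfect field of characteristic $p>0$. Its diagonal dimension is known to lie between $n$ and $2n$. Our main result is that it is always $n$ or $n+1$, with no restriction on $p$. The value is $n+1$ when $X$ is projective of positive dimension and has a non-zero top-degree form. This determines the diagonal dimension of abelian varieties, K3 surfaces and products of curves of positive genus over such fields. To prove the upper bound, we recover Hochschild homology from the K-theory of a square-zero extension of $X$ and of its $\mu_p$-equivariant category, and we show that classes coming from K-theory are represented by short Hochschild cycles. We also obtain the same bound for equivariant derived categories of finite groups of order prime to $p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

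\section*{Introduction}

Since Beilinson's work on projective space, resolutions of the diagonal have been a basic tool for describing derived categories. Let $X$ be a smooth variety of dimension $n$ over a field $k$. For an object $E$ of a triangulated category, write $\langle E\rangle_d$ for the objects obtained from $E$ by shifts, finite direct sums, direct summands and at most $d$ cones. The \emph{diagonal dimension} $\Ddim X$, introduced by Ballard and Favero \cite{BF}, is the least $d$ such that
$$\oh_\Delta\in\langle G\boxtimes H\rangle_d\quad\text{for some } G,H\in D^b(X).$$
It bounds the Rouquier dimension $\Rdim X$, which is the least $d$ such that $D^b(X)=\langle G\rangle_d$ for some $G$. By \cite[\S7]{Rou}, \cite[\S2]{BF} and \cite[Proposition 4.10]{EL}, for quasi-projective $X$ one has
\begin{equation}\label{eq_known}
n\leq \Rdim X\leq \Ddim X\leq 2n.
\end{equation}
Orlov \cite{Orl} conjectured that the first inequality is an equality.

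It is a basic problem to locate $\Ddim X$ in the interval $[n,2n]$. The lower end is attained by toric varieties \cite{HHL,FH}. On the other hand, Olander \cite{Ola} proved that a smooth projective curve of positive genus has diagonal dimension $2$, so the upper end is attained for $n=1$. Further computations concern orbifold curves and finite-dimensional algebras \cite{Ela,BGR}. Lank and Peng \cite{LP} recently extended the bound $2n$ to mildly singular varieties in any characteristic. We know of no general upper bound in the literature that is smaller than $2n$. Our main result reduces the interval to two values in positive characteristic.

\begin{theorem}[=Theorem \ref{thm_upper}, Corollary \ref{cor_exact}]\label{main_first}
Let $X$ be a smooth variety of dimension $n\geq1$ over a perfect field of characteristic $p>0$. Then
$$\Ddim X\leq n+1.$$
Equality holds if $X$ is projective and $H^0(X,\omega_X)\neq0$.
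\end{theorem}

The bound is therefore optimal for every $n$ and $p$. No liftability, ordinarity or Frobenius splitting is assumed. Over a perfect field of characteristic $p$, the diagonal dimension is exactly $n+1$ for abelian varieties, for K3 surfaces, and for smooth hypersurfaces of degree at least $n+2$ in $\mathbb{P}^{n+1}$. It is also $n+1$ for a product of $n$ curves of positive genus, although each factor has diagonal dimension $2$. For the Rouquier dimension we obtain $\Rdim X\leq n+1$. The same bounds hold for equivariant derived categories of groups of order prime to $p$ (Corollary \ref{cor_equivariant}).

The proof has three parts, which we now describe.

\subsection{Lengths of Hochschild classes}
The identity of $\oh_\Delta$ defines a class in the Hochschild homology group $\HH_n(X;\omega_X^{-1})$. We have $\Ddim X\leq d$ exactly when this class is represented by a cycle $\sum m\otimes a_1\otimes\cdots\otimes a_\ell$ in which every term has $\ell\leq d$. We then say that the class has \emph{length} at most $d$. So the upper bound is a case of the following statement.

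\begin{theorem}[=Theorem \ref{thm_length}]\label{main_second}
Let $X$ be a smooth variety over an algebraically closed field of characteristic $p>0$, and let $L$ be a line bundle on $X$. For $a\geq2$, every class in $\HH_a(X;L)$ has length at most $a+1$.
\end{theorem}

\subsection{K-theory and connective covers}
In a connective dg category, a Hochschild cycle of degree $m$ has length at most $m$. We therefore replace every Hom complex of $\Perf X$ by its connective cover, keeping all the objects, and ask which classes lift. We show that the trace from the connective K-theory of the square-zero extension $X[L]=\Spec(\oh_X\oplus L)$ lifts naturally (Proposition \ref{prop_lift}).

Two known facts enter. A stable category is the quotient of the category generated by its connective cover by a subcategory with a bounded t-structure (cf.~\cite{Kle,Efi}). The Nil K-groups of such a subcategory vanish in degrees at least $-1$ (cf.~\cite{AGH,BL}). To bring the Nil groups into play we use a form of the homotopy trick for graded rings \cite{Wei}.

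\subsection{The $\mu_p$-equivariant category}
In characteristic $p$ there are two obstructions to lifting a Hochschild class to $K(X[L])$. It need not lift to topological Hochschild homology, and a lift need not extend along the Taylor tower of K-theory \cite{LM}. We avoid both by letting $\mu_p$ scale $L$ and passing to the equivariant category. Induction, the residual action of a character $\chi$, and the forgetful functor give a complex of reduced K-theory spectra
\begin{equation}\label{eq_four}
\widetilde K(X[L])\longrightarrow \widetilde K^{\mu_p}(X[L])\xrightarrow{\,1-\chi\,}\widetilde K^{\mu_p}(X[L])\longrightarrow \widetilde K(X[L]).
\end{equation}
We prove that its total spectrum surjects onto $\HH(X;L)[1]$ on homotopy groups (Proposition \ref{prop_surjective}). As the complex has four terms, classes of degree at least $3$ only involve connective K-theory, and Proposition \ref{prop_lift} applies to them. The outer maps in \eqref{eq_four} are versions of Frobenius and Verschiebung. The shape of the complex is modelled on the relations between these operators for Witt vectors with coefficients and for Cartier modules \cite{Kal,AN}.

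\subsection{Organization of the article}
Section \ref{sec_length} translates diagonal dimension into lengths of Hochschild classes. Section \ref{sec_lift} lifts the trace to the connective cover. Section \ref{sec_four} constructs the complex \eqref{eq_four}, and Section \ref{sec_upper} uses it to prove the upper bound. Section \ref{sec_exact} contains the exact values and the equivariant version.

A variety is a separated scheme of finite type and pure dimension over $k$. We use homological grading, and $\tau_{\geq0}$ denotes the connective cover. Stable categories are small idempotent-complete stable $\infty$-categories, and $K$ is non-connective K-theory. We use freely that $K$ and $\THH$ are localizing invariants related by the Dennis trace \cite{BGT}, and that $\THH$ is symmetric monoidal.

\section{Diagonal dimension and Hochschild homology}\label{sec_length}
In this section $k$ is any field, and $X$ is a smooth variety of dimension $n$. The material is standard, and we include it to fix notation.

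An object $\cM\in D_{qc}(X)$ defines the bimodule $(F,F')\mapsto\RHom(F,F'\otimes\cM)$ over $\Perf X$. Its Hochschild homology over $k$ is
$$\HH(X;\cM)=R\Gamma(X,\Delta^*\oh_\Delta\otimes\cM).$$
Let $G\in\Perf X$, with dg endomorphism algebra $A$. Let $B_d(G)$ be the totalization of the truncated bar complex on $X\times X$ with terms $(G\boxtimes G^\vee)\otimes_kA^{\otimes\ell}$, $0\leq\ell\leq d$. Evaluation gives a map $B_d(G)\to\oh_\Delta$. The functor $R\Gamma(X,\Delta^*(-)\otimes\cM)$ takes $B_d(G)$ to the subcomplex
$$\bigoplus_{\ell\leq d}\RHom(G,G\otimes\cM)\otimes A^{\otimes\ell}[\ell]$$
of the Hochschild complex of $A$.

\begin{definition}
A class in $\HH_*(X;\cM)$ has \emph{length at most $d$} if it comes from this subcomplex for some $G$.
\end{definition}

Equivalently, the class is represented in the Hochschild complex of the dg category $\Perf X$ by a cycle whose terms all have $\ell\leq d$. Indeed, one takes for $G$ the sum of the finitely many objects occurring in the cycle.

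Duality for the regular embedding $\Delta$ gives an isomorphism, natural in $P\in D_{qc}(X\times X)$,
\begin{equation}\label{eq_duality}
\Hom(\oh_\Delta,P)\cong\pi_nR\Gamma(X,\Delta^*P\otimes\omega_X^{-1}).
\end{equation}
Let $u_X\in\HH_n(X;\omega_X^{-1})$ be the class corresponding to the identity of $\oh_\Delta$.

\begin{lemma}\label{lem_criterion}
We have $\Ddim X\leq d$ if and only if $u_X$ has length at most $d$.
\end{lemma}
\begin{proof}
By \eqref{eq_duality}, $u_X$ has length at most $d$ if and only if $B_d(G)\to\oh_\Delta$ has a section for some $G$. The object $B_d(G)$ has a filtration with $d+1$ quotients, each a direct sum of shifts of $G\boxtimes G^\vee$. Since $\oh_\Delta$ is compact, a section gives $\oh_\Delta\in\langle G\boxtimes G^\vee\rangle_d$ by \cite[Proposition 2.2.4]{BvdB}.

Conversely, let $\oh_\Delta\in\langle G\boxtimes H\rangle_d$. After enlarging $G$ we may assume that $H=G^\vee$. The functor $\RHom(G\boxtimes G^\vee,-)$ takes the augmented bar complex to the augmented bar complex of $A$, which is split exact. So each of the $d+1$ maps
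$$\oh_\Delta\to\oh_\Delta/B_0(G)\to\cdots\to\oh_\Delta/B_d(G)$$
vanishes on $\Hom^*(G\boxtimes G^\vee,-)$. By the ghost lemma \cite[Lemma 4.11]{Rou} their composite is zero, which gives the section.
\end{proof}

\begin{lemma}\label{lem_base_change}
If $k$ is perfect, then $\Ddim X=\Ddim X_{\bar k}$.
\end{lemma}
\begin{proof}
Base change gives $\Ddim X_{\bar k}\leq\Ddim X$. Conversely, a relation $\oh_\Delta\in\langle G\boxtimes H\rangle_d$ over $\bar k$ descends to a finite extension $k'/k$. Push it forward along $(X\times X)_{k'}\to X\times X$. The diagonal goes to a sum of copies of $\oh_\Delta$. Since $k'$ is a direct factor of $k'\otimes_kk'$, the object $G\boxtimes_{k'}H$ goes to a direct summand of the external product of the pushforwards of $G$ and $H$.
\end{proof}

\section{Lifting the trace to the connective cover}\label{sec_lift}
In this section we show that the trace from connective K-theory factors naturally through the connective cover of a category. No ground field is involved.

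\subsection{Laced categories}
We use the language of \cite{HNS}. A \emph{laced category} $(\cA,M)$ is a stable category with a biexact functor $M\colon\cA^{op}\times\cA\to\Sp$. A laced functor $(\cA,M)\to(\cA',M')$ is an exact functor $f$ with a map $M\to M'(f-,f-)$. We write $\id$ for the bimodule of mapping spectra.

The pairs $(F,\varphi)$ with $\varphi\in\Omega^\infty M(F,F)$ form a stable category. Let $\cD(\cA,M)$ be its thick subcategory generated by the objects $(F,0)$. These generators have mapping spectra
\begin{equation}\label{eq_maps}
\map(F,F')\oplus M(F,F')[-1],
\end{equation}
and $\cD(\cA,M)$ is the category of perfect modules over the split square-zero extension $\cA\oplus M[-1]$; see \cite[\S2.1]{HNS}. Put
$$\widetilde K(\cA;M)=\fib\big(K(\cD(\cA,M))\to K(\cA)\big).$$

Writing $\cD=\cD(\cA,M)$, we have a tautological laced functor $(\cD,\id)\to(\cA,M)$. For $r\geq1$ it gives a map
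$$\tr_r\colon K(\cD)\longrightarrow\THH(\cD)\simeq\THH(\cD;\id^{\otimes r})\longrightarrow\THH(\cA;M^{\otimes r}),$$
where the tensor powers are taken over the category. This map is natural for laced functors, and sends $(F,\varphi)$ to the trace of $\varphi^r$.

\subsection{Connective covers}
Let $\cA^\flat$ be the category of compact objects among the additive functors $\cA^{op}\to\Sp$. It is generated by the functors $yF=\tau_{\geq0}\map(-,F)$, and
$$\map(yF,yF')=\tau_{\geq0}\map(F,F').$$
The biadditive functor $\tau_{\geq0}M$ extends to a bimodule $M^\flat$ on $\cA^\flat$. This construction is functorial, it takes $\id$ to $\id$, and there is a natural laced functor $(\cA^\flat,M^\flat)\to(\cA,M)$.

\begin{lemma}[cf.~\cite{Kle,Efi}]\label{lem_kernel}
There is a localization sequence $\cK\to\cA^\flat\to\cA$ in which $\cK$ has a bounded t-structure.
\end{lemma}
\begin{proof}
Let $F'\to F\to F''$ be a cofibre sequence in $\cA$. By the long exact sequence, the total cofibre of $yF'\to yF\to yF''$ is the discrete functor
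$$\operatorname{coker}\big(\Hom(-,F)\to\Hom(-,F'')\big).$$
These are exactly the finitely presented additive functors on the homotopy category of $\cA$. That category has weak kernels, so such functors are closed under kernels, cokernels and extensions. The thick subcategory $\cK\subset\cA^\flat$ that they generate therefore consists of the functors with finitely many non-zero homotopy groups, all finitely presented. The pointwise t-structure restricts to a bounded t-structure on $\cK$.

An additive functor is right orthogonal to $\cK$ if and only if it is exact. So the quotient by $\operatorname{Ind}\cK$ is $\operatorname{Ind}\cA$, and the quotient functor takes $yF$ to $F$.
\end{proof}

\subsection{Nil terms and residues}
Put $\cT=\Perf\bS[t^{\pm1}]$, and let $\cN$ be the kernel of the localization $\Perf\bS[t^{-1}]\to\cT$. Then $\cA\otimes\cN$ is the category of objects of $\cA$ with a nilpotent endomorphism. For $E=K$ or $\THH$, set
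$$E^{\nil}(\cA)=\cofib\big(E(\cA)\to E(\cA\otimes\cN)\big),$$
where the map equips an object with the zero endomorphism. This is again a localizing invariant.

\begin{lemma}[cf.~\cite{BL}]\label{lem_nil}
The map $\tau_{\geq0}K^{\nil}(\cA^\flat)\to\tau_{\geq0}K^{\nil}(\cA)$ is an equivalence.
\end{lemma}
\begin{proof}
With $\cK$ as in Lemma \ref{lem_kernel}, it suffices to show that $\pi_iK^{\nil}(\cK)=0$ for $i\geq-1$. The map $K(\cK)\to K(\cK\otimes\cN)$ is split injective. The category $\cK\otimes\cN$ has a bounded t-structure, whose heart consists of the objects of $\cK^\heartsuit$ with a nilpotent endomorphism.

In degrees $i\geq0$, a stable category with a bounded t-structure has the same K-groups as its heart \cite[Theorem 6.1]{Bar}. Quillen's d\'evissage \cite{Qui} then gives $K_i(\cK)\cong K_i(\cK\otimes\cN)$. In degree $-1$, the K-group of any stable category with a bounded t-structure is zero \cite[Theorem 1.1]{AGH}.
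\end{proof}

Multiplication by $\{t\}\in K_1(\cT)$, followed by the boundary map $\partial$ of the localization sequence defining $\cN$, gives a residue map
$$\rho\colon E(\cA\otimes\cT)\longrightarrow\Sigma^{-1}E(\cA\otimes\cT)\xrightarrow{\ \partial\ }E(\cA\otimes\cN)\longrightarrow E^{\nil}(\cA).$$
It commutes with the Dennis trace. For $E=\THH$ it is the tensor product of $\THH(\cA)$ with the map $\rho\colon\THH(\cT)\to\THH^{\nil}(\bS)$.

\begin{lemma}\label{lem_residue}
There is a map $b\colon\THH^{\nil}(\bS)\to\bS$ with $b\rho(t)=1$, where $t\in\pi_0\THH(\cT)$.
\end{lemma}
\begin{proof}
The grading by powers of $t$ gives $\THH(\cT)=\bigoplus_{j\in\mathbb Z}\Sigma^\infty_+S^1$. Let $b'\colon\THH(\cT)\to\Sigma\bS$ be the projection to the top cell of the summand $j=1$. The spectrum $\THH(\bS[t^{-1}])$ maps to the summands $j\leq0$. So $b'$ factors through $\partial$, and gives a map $\THH(\cN)\to\bS$.

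The class $\{t\}$ is the fundamental class of the summand $j=0$, and $t\cdot\{t\}$ is that of the summand $j=1$. Hence $b'(\{t\})=0$ and $b'(t\cdot\{t\})=\pm1$. The map $\bS\to\THH(\cN)$ with cofibre $\THH^{\nil}(\bS)$ is the class of $\cofib(t^{-1})$, which is $\pm\partial\{t\}$. Our map therefore descends to $\THH^{\nil}(\bS)$, and up to sign it is the required $b$.
\end{proof}

\begin{proposition}\label{prop_lift}
The restriction of $\tr_1$ to connective K-theory has a factorization
$$\tau_{\geq0}K(\cD(\cA,M))\longrightarrow\THH(\cA^\flat;M^\flat)\longrightarrow\THH(\cA;M)$$
which is natural in the laced category $(\cA,M)$.
\end{proposition}
\begin{proof}
Write $\cD=\cD(\cA,M)$. The natural functor $\cD\otimes\cT\to\cD(\cA\otimes\cT,M\otimes\id)$ is an equivalence, since it is fully faithful on generators by \eqref{eq_maps} and its image generates. Consider the laced functor $(\cA,M)\to(\cA\otimes\cT,M\otimes\id)$ given by extension of scalars, multiplied by $t$ on the bimodule. It induces
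$$h\colon\cD\to\cD\otimes\cT,\qquad(F,\varphi)\mapsto(F[t^{\pm1}],t\varphi).$$
Using Lemma \ref{lem_nil} for $\cD$, we define the lift to be the composite
\begin{multline*}
\tau_{\geq0}K(\cD)\xrightarrow{\rho h}\tau_{\geq0}K^{\nil}(\cD)\simeq\tau_{\geq0}K^{\nil}(\cD^\flat)\longrightarrow\THH(\cD^\flat)\otimes\THH^{\nil}(\bS)\\
\xrightarrow{1\otimes b}\THH(\cD^\flat)\longrightarrow\THH(\cA^\flat;M^\flat).
\end{multline*}
The last map is obtained by applying $(-)^\flat$ to the tautological laced functor. Every map is natural in $(\cA,M)$.

Now compose with the map to $\THH(\cA;M)$. By the naturality of the Dennis trace and of the tautological functor, the result is $\tr_1$ followed by
$$\THH(\cA;M)\xrightarrow{1\otimes t}\THH(\cA;M)\otimes\THH(\cT)\xrightarrow{1\otimes b\rho}\THH(\cA;M).$$
This composite is the identity by Lemma \ref{lem_residue}, through a homotopy which does not depend on $(\cA,M)$.
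\end{proof}

\section{A four-term complex from the $\mu_p$-equivariant category}\label{sec_four}
In this section we construct the complex \eqref{eq_four}. We will apply it to several invariants at once, so we construct it universally in a category of quivers.

\subsection{Quivers}
Let $\cQ$ be the following $(2,1)$-category. An object is a pair $Q=(\cB,N)$, where $\cB=(\mathrm{vect}_{\Fp})^I$ for a finite set $I$, and $N\colon\cB^{op}\times\cB\to\mathrm{vect}_{\Fp}$ is bilinear. Here $\mathrm{vect}$ denotes finite-dimensional vector spaces. Thus $Q$ is a finite quiver with vertex set $I$. Morphisms are linear functors $f$ together with a map $N\to N'(f-,f-)$, and $2$-morphisms are the compatible natural isomorphisms.

Disjoint union is both the product and the coproduct in $\cQ$. We call a functor from $\cQ$ to a stable $\infty$-category \emph{additive} if it preserves finite products. All the functors on $\cQ$ considered below are additive.

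Let $\be$ be the quiver with one vertex and one loop, and let $\bc$ be the oriented cycle with vertex set $\mathbb Z/p$. A morphism $\be\to Q$ is an object of the category $\Rep Q$ of representations of $Q$. Consider the morphisms
$$\be\xrightarrow{\ \iota\ }\bc\xrightarrow{\ \chi\ }\bc\xrightarrow{\ \pi\ }\be.$$
Here $\iota$ is the representation with $\Fp$ at each vertex and the identity on each arrow, $\chi$ is the rotation, and $\pi$ takes the direct sum over the vertices. There are evident isomorphisms $\chi\iota\cong\iota$ and $\pi\chi\cong\pi$.

An $\Fp$-linear laced category $(\cA,M)$ can be tensored over $\Fp$ with $Q$. This gives a laced category $(\cA,M)\otimes Q=(\cA^I,M\otimes N)$, functorially in both variables. Morphisms of $\cQ$ act through finite direct sums and $\Fp$-linear maps, and these commute with $\tau_{\geq0}$. Hence, naturally in $Q$,
\begin{equation}\label{eq_flat}
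\big((\cA,M)\otimes Q\big)^\flat\simeq(\cA^\flat,M^\flat)\otimes Q.
\end{equation}

\begin{remark}\label{rmk_geometry}
Let $(\cA,M)=(\Perf X,L[1])$. Then $\cD((\cA,M)\otimes\be)=\Perf X[L]$. The category $\cD((\cA,M)\otimes\bc)$ consists of the $\mathbb Z/p$-graded perfect modules over $\oh_X\oplus L$, with $L$ in degree one. In other words, it is $\Perf^{\mu_p}X[L]$. The morphisms $\iota$, $\chi$ and $\pi$ act as induction, tensoring with a character, and the forgetful functor.
\end{remark}

\subsection{The total complex}
For an additive functor $\Phi$ on $\cQ$, put
$$C(\Phi)=\cofib\big(1-\chi\colon\Phi(\bc)\to\Phi(\bc)\big).$$
The two isomorphisms above give maps
\begin{equation}\label{eq_sequence}
\Sigma\Phi(\be)\xrightarrow{\ \bar\iota\ }C(\Phi)\xrightarrow{\ \bar\pi\ }\Phi(\be).
\end{equation}

\begin{lemma}\label{lem_null}
The composite \eqref{eq_sequence} has a null-homotopy which is natural in $\Phi$.
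\end{lemma}
\begin{proof}
Additive functors factor through the additive $\infty$-category obtained by group-completing the mapping spaces of $\cQ$. In that category the endomorphism spectrum of $\be$ is the direct sum K-theory $K^\oplus(\Rep\be)$. Up to sign, the composite \eqref{eq_sequence} is the action of the class $\gamma\in K_1^\oplus(\Rep\be)$ of the automorphism $\pi\iota\cong\pi\chi\iota\cong\pi\iota$. We must show that $\gamma=0$.

The representation $\pi\iota$ is the $\Fp[x]$-module $\Fp[x]/(x^p-1)$, and the automorphism is multiplication by $x^{\pm1}$. It has order $p$. So $\gamma$ is the image of an element of $K_1(\Lambda)$ killed by $p$, where
$$\Lambda=\End_{\Fp[x]}\Big(\bigoplus_{j=1}^p\Fp[x]/(x-1)^j\Big).$$
This is the Auslander algebra of $\Fp[x]/(x-1)^p$. It has global dimension $2$, and its simple modules are $p$ one-dimensional modules. By resolution and d\'evissage \cite{Qui}, $K_1(\Lambda)=(\Fp^\times)^p$. This group has no $p$-torsion.
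\end{proof}

We fix a null-homotopy of $\gamma$. It gives a natural map $s\colon\Sigma^2\Phi(\be)\to\cofib(\bar\pi)$.

\begin{definition}
The \emph{total complex} of $\Phi$ is $\Tot\Phi=\cofib(s)$.
\end{definition}

The functor $\Tot$ is exact. It commutes with colimits in $\Phi$ and with exact functors on the target. The object $\Tot\Phi$ has a filtration with quotients
\begin{equation}\label{eq_pieces}
\Phi(\be),\quad\Sigma\Phi(\bc),\quad\Sigma^2\Phi(\bc),\quad\Sigma^3\Phi(\be),
\end{equation}
and the connecting maps between consecutive quotients are $\pi$, $1-\chi$ and $\iota$, up to sign.

\begin{lemma}\label{lem_amplitude}
Let $\Phi\colon\cQ\to\Sp$ be additive. Then $\pi_m\Tot(\tau_{\geq0}\Phi)\to\pi_m\Tot\Phi$ is surjective for $m\geq3$.
\end{lemma}
\begin{proof}
By \eqref{eq_pieces}, the cofibre $\Tot(\tau_{\leq-1}\Phi)$ has no homotopy in degrees at least $3$.
\end{proof}

\subsection{The total complex of topological Hochschild homology}
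For $r\geq1$, put $\Theta_r(Q)=\THH(\cB;N^{\otimes r})$. This is an additive functor from $\cQ$ to $\THH(\Fp)$-modules. Its value at $Q$ is free on the based closed paths of length $r$ in $Q$.

\begin{proposition}\label{prop_theta}
\leavevmode
\begin{enumerate}
\item If $p$ divides $r$, then $\Tot\Theta_r=0$.
\item We have $\Tot\Theta_1\simeq\Fp$ as a $\THH(\Fp)$-module.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) On $\pi_0$, the maps $\iota$, $1-\chi$ and $\pi$ form the complex
$$0\to\Fp\xrightarrow{\text{diagonal}}\Fp^{\,p}\xrightarrow{1-\text{shift}}\Fp^{\,p}\xrightarrow{\text{sum}}\Fp\to0,$$
which is exact. All four modules are free on generators of degree $0$, so the complex is exact on every homotopy group. The spectral sequence of the filtration \eqref{eq_pieces} thus vanishes from its second page on.

(2) Since $\Theta_1(\bc)=0$, the map $s$ for $\Theta_1$ is multiplication by an element $s(1)\in\THH_2(\Fp)$. By B\"okstedt's theorem \cite{Bok}, $\THH_*(\Fp)=\Fp[\sigma]$ with $\sigma$ of degree $2$. So it suffices to show that $s(1)\neq0$.

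The Tate diagonal on the cyclic bar construction gives a Frobenius map
$$\phi\colon\Theta_1\to\Theta_p^{tC_p};$$
see \cite[Construction 6.31]{KMN}, and \cite{LM,CLMPZ} for categories with several objects. It is natural for linear functors with a map of bimodules, and both sides invert equivalences of such pairs. Hence it is a transformation of functors on $\cQ$.

At $\be$, the map $\phi$ is the cyclotomic Frobenius of $\THH(\Fp)$, so $\phi(1)=1$. This element is non-zero, since $\THH(\Fp)^{tC_p}$ has a ring map to $\Fp^{tC_p}$. By (1) and the exactness of the Tate construction, $s$ is an equivalence for $\Theta_p^{tC_p}$. Therefore $\phi(s(1))=s(\phi(1))\neq0$.
\end{proof}

\begin{corollary}\label{cor_HH}
For an $\Fp$-linear laced category $(\cA,M)$ there is a natural equivalence
$$\Tot\big(Q\mapsto\THH((\cA,M)\otimes Q)\big)\simeq\HH(\cA/\Fp;M).$$
\end{corollary}
\begin{proof}
The functor in question is $\THH(\cA;M)\otimes_{\THH(\Fp)}\Theta_1$. By Proposition \ref{prop_theta}, its total complex is $\THH(\cA;M)\otimes_{\THH(\Fp)}\Fp$, which is $\HH(\cA/\Fp;M)$.
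\end{proof}

\section{The upper bound}\label{sec_upper}
In this section we prove Theorem \ref{main_second} and the first part of Theorem \ref{main_first}. Until Theorem \ref{thm_upper}, the field $k$ is algebraically closed of characteristic $p$, $X$ is a smooth variety over $k$, and $L$ is a line bundle on $X$. As $k$ is perfect, we have $\HH(k/\Fp)=k$. So Hochschild homology of $k$-linear categories is the same over $\Fp$ and over $k$.

\subsection{The Taylor tower}
We need the following theorem of Lindenstrauss and McCarthy. Its linear part is due to Dundas and McCarthy \cite{DM}.

\begin{theorem}[{\cite[Corollary 5.7, Theorem 9.2, Corollary 9.3]{LM}}]\label{thm_LM}
Let $R$ be a ring, and let $M$ range over the $1$-connective simplicial $R$-bimodules. Let $P_r$ and $D_r=\fib(P_r\to P_{r-1})$ be the stages and layers of the Taylor tower of $M\mapsto\widetilde K(\Perf R;M)$.
\begin{enumerate}
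\item There is an equivalence $D_r(M)\simeq\THH(R;M^{\otimes_Rr})_{hC_r}$, under which the map to $\THH(R;M^{\otimes_Rr})$ induced by $\tr_r$ is the norm. In particular, $\tr_1$ identifies $P_1(M)$ with $\THH(R;M)$.
\item The tower converges, and the fibre of $\widetilde K(\Perf R;M)\to P_r(M)$ is $(r+1)$-connective.
\end{enumerate}
\end{theorem}

Here $\widetilde K(\Perf R;M)$ is the relative K-theory of the connective square-zero extension $R\oplus M[-1]\to R$. It is the same for connective and non-connective K-theory.

For an open set $U\subset X$ and a $1$-connective complex $V$ of $k$-vector spaces, put
$$\Phi_{U,V}(Q)=\widetilde K\big((\Perf U,\,L\otimes_kV)\otimes Q\big),\qquad\Phi_U=\Phi_{U,k[1]}.$$
By Remark \ref{rmk_geometry}, $\Tot\Phi_X$ is the total spectrum of \eqref{eq_four}. If $U=\Spec R$ is affine, Theorem \ref{thm_LM} for the ring $R^I$ describes the Taylor tower of $V\mapsto\Phi_{U,V}(Q)$. Taylor towers are functorial, so its layers $D_r(V)$ are functors on $\cQ$.

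\begin{lemma}\label{lem_layers}
If $U$ is affine and $p$ divides $r$, then $\Tot D_r(V)=0$.
\end{lemma}
\begin{proof}
The map $\tr_r$ induces a transformation, natural in $V$ and $Q$,
$$D_r(V)(Q)\longrightarrow\THH(R;L^{\otimes r}\otimes V^{\otimes r})\otimes_{\THH(\Fp)}\Theta_r(Q).$$
The $r$-th cross effect in $V$ of the target is
$$\bigoplus_{w\in\Sigma_r}Z_w\otimes_{\THH(\Fp)}\Theta_r(Q),\qquad Z_w=\THH(R;L^{\otimes r}\otimes V_{w(1)}\otimes\cdots\otimes V_{w(r)}).$$
The group $C_r$ permutes the summands freely. Project onto those with $w(1)=1$, which represent the orbits. We obtain a map
$$\mathrm{cr}_rD_r(V_1,\dots,V_r)\longrightarrow\bigoplus_{w(1)=1}Z_w\otimes_{\THH(\Fp)}\Theta_r$$
of functors on $\cQ$. By Theorem \ref{thm_LM}(1) it is an equivalence at every $Q$. So $\Tot$ kills the cross effect, by Proposition \ref{prop_theta}(1). Finally, $D_r$ is $r$-homogeneous, so $D_r(V)\simeq\mathrm{cr}_rD_r(V,\dots,V)_{h\Sigma_r}$ naturally \cite[\S3]{Goo}.
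\end{proof}

\subsection{Hochschild classes come from the total complex}
By Corollary \ref{cor_HH}, the trace $\tr_1$ induces a map $\Tot\Phi_U\to\HH(U;L[1])$. Lemma \ref{lem_layers} removes some of the layers in its fibre. We separate the remaining ones from Hochschild homology by their weights.

\begin{proposition}\label{prop_surjective}
The map $\pi_m\Tot\Phi_X\to\HH_m(X;L[1])$ is surjective for every $m$.
\end{proposition}
\begin{proof}
Let $F(U)$ be the fibre of $\Tot\Phi_U\to\HH(U;L[1])$. Choose a cover of $X$ by $c$ affine open sets, and a power $q$ of $p$ with $q\geq\max(4,m+c)$. The group $\mathbb F_q^\times\subset k^\times$ acts on $V=k[1]$ by scalars, and hence on all the spectra above.

Let $\fm_r\subset\mathbb Z[\mathbb F_q^\times]$ be the kernel of the ring homomorphism to $k$ given by $\lambda\mapsto\lambda^r$. It is a maximal ideal. We have $\fm_r=\fm_1$ exactly when the two characters are conjugate under Frobenius. For $1\leq r\leq q-2$ this means that $r$ is a power of $p$.

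Suppose first that $U$ is affine, and let $2\leq r\leq q-2$. If $r$ is a power of $p$, then $\Tot D_r(V)=0$ by Lemma \ref{lem_layers}. Otherwise $\fm_r\neq\fm_1$. The element $\lambda$ acts on the $r$-th tensor power of the bimodule by the scalar $\lambda^r$. So $\fm_r$ kills the second page of the homotopy orbit spectral sequence for $D_r(V)(Q)$. It follows that the localization $(\pi_*\Tot D_r(V))_{\fm_1}$ is zero. By Theorem \ref{thm_LM}(2) and \eqref{eq_pieces}, the fibre of $\Tot\Phi_U\to\Tot P_{q-2}$ is $(q-1)$-connective. Therefore
$$(\pi_iF(U))_{\fm_1}=0\quad\text{for } i\leq q-2.$$

The presheaves $U\mapsto\Phi_U(\be)$ and $U\mapsto\Phi_U(\bc)$ satisfy Zariski descent, by Remark \ref{rmk_geometry} and Thomason's localization theorem \cite{TT}. So does $U\mapsto\HH(U;L[1])$, and hence so does $F$. As $X$ is separated, $F(X)$ is the limit of a punctured $c$-cube of values of $F$ on affine open sets. Thus $(\pi_iF(X))_{\fm_1}=0$ for $i\leq q-1-c$, and in particular for $i=m-1$.

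The cokernel of the map in the statement embeds in $\pi_{m-1}F(X)$, so its localization at $\fm_1$ vanishes. It is also killed by $\fm_1$, because $\mathbb F_q^\times$ acts on $\HH_m(X;L[1])$ by scalar multiplication. Hence it is zero.
\end{proof}

\subsection{Proof of the upper bound}

\begin{theorem}[=Theorem \ref{main_second}]\label{thm_length}
For $a\geq2$, every class in $\HH_a(X;L)$ has length at most $a+1$.
\end{theorem}
\begin{proof}
Put $m=a+1\geq3$ and $(\cA,M)=(\Perf X,L[1])$, so that $\HH_a(X;L)=\HH_m(\cA;M)$. Apply Proposition \ref{prop_lift} to $(\cA,M)\otimes Q$ and use \eqref{eq_flat}. We obtain a factorization of the trace, natural in $Q$,
$$\tau_{\geq0}\Phi_X(Q)\longrightarrow\THH\big((\cA^\flat,M^\flat)\otimes Q\big)\longrightarrow\THH\big((\cA,M)\otimes Q\big).$$
Taking total complexes and using Corollary \ref{cor_HH}, we get
$$\pi_m\Tot(\tau_{\geq0}\Phi_X)\longrightarrow\HH_m(\cA^\flat;M^\flat)\longrightarrow\HH_m(\cA;M).$$
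The composite is surjective by Lemma \ref{lem_amplitude} and Proposition \ref{prop_surjective}. So the second map is surjective.

By Morita invariance, $\HH(\cA^\flat;M^\flat)$ is the Hochschild complex of the dg category $\tau_{\geq0}\cA$ with coefficients in $\tau_{\geq0}M$. In this complex a chain of length $\ell$ has degree at least $\ell$. A cycle of degree $m$ therefore has length at most $m$.
\end{proof}

\begin{theorem}\label{thm_upper}
Let $X$ be a smooth variety of dimension $n$ over a perfect field of characteristic $p>0$. Then $\Ddim X\leq n+1$.
\end{theorem}
\begin{proof}
For $n\leq1$ this follows from \eqref{eq_known}. For $n\geq2$, we may assume that the field is algebraically closed by Lemma \ref{lem_base_change}. Theorem \ref{thm_length} with $L=\omega_X^{-1}$ shows that $u_X$ has length at most $n+1$. We conclude by Lemma \ref{lem_criterion}.
\end{proof}

\section{Exact values and equivariant derived categories}\label{sec_exact}
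In this section we show that the bound of Theorem \ref{thm_upper} is attained, and we extend it to finite group actions.

\subsection{Varieties with a top-degree form}
For curves, the following lower bound is Olander's theorem \cite[Theorem 1]{Ola}. We give a short proof that works in every dimension.

\begin{proposition}\label{prop_lower}
Let $X$ be a smooth projective variety of dimension $n\geq1$ over a field, with $H^0(X,\omega_X)\neq0$. Then $\Ddim X\geq n+1$.
\end{proposition}
\begin{proof}
We may assume that $k$ is algebraically closed and that $X$ is connected. Let $\eta=\Spec k(X)$ be the generic point, and let $0\neq\theta\in H^0(X,\omega_X)$. Suppose that $\Ddim X\leq n$. By Lemma \ref{lem_criterion}, the class $\theta u_X\in\HH_n(X;\oh_X)$ has length at most $n$. So it comes from a class $z\in\HH_n(A)$ of length at most $n$, where $A$ is the dg endomorphism algebra of a perfect complex $G$.

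The class $u_X$ generates the sheaf $\pi_n(\Delta^*\oh_\Delta)\otimes\omega_X^{-1}\cong\oh_X$. Hence $z$ has non-zero image under the map
\begin{equation}\label{eq_generic}
\HH_n(A)\longrightarrow\HH_n(\End G_\eta)\cong\HH_n(k(X))=\Omega^n_{k(X)/k}.
\end{equation}
We show that this image is zero.

Put $\Lambda=H^*(A)$ and $W=H^*(G_\eta)$. Filtering by length gives compatible spectral sequences, whose second pages are the bigraded Hochschild homologies of $\Lambda$ and of $\End_{k(X)}W$. The latter is $\Omega^\ell_{k(X)/k}$ in length $\ell$, concentrated in internal degree $0$. So the target of \eqref{eq_generic} is its own graded piece of length $n$. The image of $z$ is thus the image of its leading term, which is a class of length $n$ for $\Lambda$.

On Hochschild chains of $\Lambda$, the map to those of $k(X)$ is the supertrace
$$a_0\otimes\cdots\otimes a_n\longmapsto\sum\pm(a_0)_{i_0i_1}\otimes(a_1)_{i_1i_2}\otimes\cdots\otimes(a_n)_{i_ni_0},$$
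taken in a homogeneous basis of $W$. The algebra $\Lambda$ is finite-dimensional, so its radical $J$ is a nilpotent graded ideal. Choose the basis adapted to the filtration $J^iW$. Then all the matrices are block triangular, and only the diagonal blocks contribute to the sum. The map therefore factors through the Hochschild complex of $\Lambda/J$. This is a product of graded matrix algebras over $k$, and it has no Hochschild homology in positive length. So the image of $z$ is zero, a contradiction.
\end{proof}

Together with Theorem \ref{thm_upper}, this completes the proof of Theorem \ref{main_first}.

\begin{corollary}\label{cor_exact}
Let $X$ be a smooth projective variety of dimension $n\geq1$ over a perfect field of characteristic $p>0$. If $H^0(X,\omega_X)\neq0$, then $\Ddim X=n+1$.
\end{corollary}

\begin{remark}
For a smooth projective $X$ with $H^0(X,\omega_X)=0$, our results leave the two values $n$ and $n+1$, and we do not decide between them in general. The proof of Theorem \ref{thm_upper} also does not exhibit the objects $G$ and $H$.
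\end{remark}

\subsection{Equivariant derived categories}
Let a finite group $\Gamma$, of order invertible in $k$, act on a smooth variety $X$. The identity functor of $D^b_\Gamma(X)$ has Fourier--Mukai kernel $\mathrm{Ind}_\Gamma^{\Gamma\times\Gamma}\oh_\Delta$; see \cite{BFK} and \cite[\S6]{CHLZZ}. The diagonal dimension of $D^b_\Gamma(X)$, in the sense of \cite{EL}, is the least $d$ such that this kernel lies in $\langle G\boxtimes H\rangle_d$ for some $G,H\in D^b_\Gamma(X)$.

\begin{corollary}\label{cor_equivariant}
We have $\Ddim D^b_\Gamma(X)=\Ddim X$. In particular, over a perfect field of characteristic $p>0$ we have $\Ddim D^b_\Gamma(X)\leq\dim X+1$, with equality under the hypotheses of Corollary \ref{cor_exact}.
\end{corollary}
\begin{proof}
The sheaf underlying $\mathrm{Ind}_\Gamma^{\Gamma\times\Gamma}\oh_\Delta$ is the direct sum of the structure sheaves of the graphs of the elements of $\Gamma$. It has $\oh_\Delta$ as a direct summand, so $\Ddim X\leq\Ddim D^b_\Gamma(X)$.

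Conversely, induction from the trivial group to $\Gamma\times\Gamma$ preserves external products. It takes $\oh_\Delta$ to $\mathrm{Ind}_\Gamma^{\Gamma\times\Gamma}(\oh_\Delta\otimes k[\Gamma])$. This has the kernel of the identity as a direct summand, because $|\Gamma|$ is invertible in $k$.
\end{proof}

We finish with an application to the tensor powers of the path algebra $B$ of the quiver $\bullet\to\bullet$, whose dimensions were studied by Elagin \cite[\S7]{Ela}.

\begin{corollary}
Let $k$ be algebraically closed of characteristic $p\neq0,3$. Then $\Ddim\Perf(B^{\otimes3m})=m+1$ for every $m\geq1$.
\end{corollary}
\begin{proof}
The algebra $B^{\otimes3}$ is derived equivalent to the weighted projective line of type $(3,3,3)$ \cite{KLM}. This line is $[E/\mu_3]$, where $E$ is the Fermat cubic curve and $\mu_3$ scales one coordinate. Hence $\Perf(B^{\otimes3m})\simeq D^b_{\mu_3^m}(E^m)$, and Corollary \ref{cor_equivariant} applies.
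\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AGH} B.~Antieau, D.~Gepner and J.~Heller, \emph{K-theoretic obstructions to bounded t-structures}, Invent. Math. 216 (2019).

\bibitem{AN} B.~Antieau and T.~Nikolaus, \emph{Cartier modules and cyclotomic spectra}, J. Amer. Math. Soc. 34 (2021).

\bibitem{BF} M.~Ballard and D.~Favero, \emph{Hochschild dimensions of tilting objects}, Int. Math. Res. Not. (2012).

\bibitem{BFK} M.~Ballard, D.~Favero and L.~Katzarkov, \emph{A category of kernels for equivariant factorizations and its implications for Hodge theory}, Publ. Math. IH\'ES 120 (2014).

\bibitem{Bar} C.~Barwick, \emph{On exact $\infty$-categories and the theorem of the heart}, Compos. Math. 151 (2015).

\bibitem{BGR} A.~Bhaduri, I.~Goldberg and A.-A.~Robotis, \emph{Dimension theory of noncommutative curves}, arXiv:2410.18061.

\bibitem{BGT} A.~Blumberg, D.~Gepner and G.~Tabuada, \emph{A universal characterization of higher algebraic K-theory}, Geom. Topol. 17 (2013).

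\bibitem{Bok} M.~B\"okstedt, \emph{The topological Hochschild homology of $\mathbb Z$ and $\mathbb Z/p$}, preprint, Bielefeld (1985). See also T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018), \S IV.4.

\bibitem{BvdB} A.~Bondal and M.~Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. 3 (2003).

\bibitem{BL} R.~Burklund and I.~Levy, \emph{On the K-theory of regular coconnective algebras}, Selecta Math. 29 (2023).

\bibitem{CLMPZ} J.~Campbell, J.~Lind, C.~Malkiewich, K.~Ponto and I.~Zakharevich, \emph{K-theory of endomorphisms, the TR-trace, and zeta functions}, arXiv:2005.04334.

\bibitem{CHLZZ} S.~Casalaina-Martin, X.~Hu, X.~Lin, S.~Zhang and Z.~Zhang, \emph{Three approaches to a categorical Torelli theorem for cubic threefolds of non-Eckardt type via the equivariant Kuznetsov components}, arXiv preprint (2024).

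\bibitem{DM} B.~Dundas and R.~McCarthy, \emph{Stable K-theory and topological Hochschild homology}, Ann. of Math. 140 (1994).

\bibitem{Efi} A.~Efimov, \emph{K-theory and localizing invariants of large categories}, arXiv:2405.12169.

\bibitem{Ela} A.~Elagin, \emph{Calculating dimension of triangulated categories: path algebras, their tensor powers and orbifold projective lines}, arXiv:2004.04694.

\bibitem{EL} A.~Elagin and V.~Lunts, \emph{Three notions of dimension for triangulated categories}, J. Algebra 569 (2021).

\bibitem{FH} D.~Favero and J.~Huang, \emph{Rouquier dimension is Krull dimension for normal toric varieties}, Eur. J. Math. 9 (2023).

\bibitem{Goo} T.~Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. 7 (2003).

\bibitem{HHL} A.~Hanlon, J.~Hicks and O.~Lazarev, \emph{Resolutions of toric subvarieties by line bundles and applications}, Forum Math. Pi 12 (2024).

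\bibitem{HNS} Y.~Harpaz, T.~Nikolaus and V.~Saunier, \emph{Trace methods for stable categories I: The linear approximation of algebraic K-theory}, arXiv:2411.04743.

\bibitem{Kal} D.~Kaledin, \emph{Witt vectors as a polynomial functor}, Selecta Math. 24 (2018).

\bibitem{Kle} J.~Klemenc, \emph{The stable hull of an exact $\infty$-category}, Homology Homotopy Appl. 24 (2022).

\bibitem{KMN} A.~Krause, J.~McCandless and T.~Nikolaus, \emph{Polygonic spectra and TR with coefficients}, arXiv:2302.07686.

\bibitem{KLM} D.~Kussin, H.~Lenzing and H.~Meltzer, \emph{Triangle singularities, ADE-chains, and weighted projective lines}, Adv. Math. 237 (2013).

\bibitem{LP} P.~Lank and F.~Peng, \emph{Remarks on diagonal dimension for algebraic stacks}, arXiv:2605.13416.

\bibitem{LM} A.~Lindenstrauss and R.~McCarthy, \emph{On the Taylor tower of relative K-theory}, Geom. Topol. 16 (2012). Numbering as in arXiv:0903.2248.

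\bibitem{Ola} N.~Olander, \emph{The diagonal dimension of curves}, Int. Math. Res. Not. (2023); arXiv:2106.15657.

\bibitem{Orl} D.~Orlov, \emph{Remarks on generators and dimensions of triangulated categories}, Mosc. Math. J. 9 (2009).

\bibitem{Qui} D.~Quillen, \emph{Higher algebraic K-theory I}, Lecture Notes in Math. 341 (1973).

\bibitem{Rou} R.~Rouquier, \emph{Dimensions of triangulated categories}, J. K-Theory 1 (2008).

\bibitem{TT} R.~Thomason and T.~Trobaugh, \emph{Higher algebraic K-theory of schemes and of derived categories}, The Grothendieck Festschrift III (1990).

\bibitem{Wei} C.~Weibel, \emph{Module structures on the K-theory of graded rings}, J. Algebra 105 (1987).

\end{thebibliography}

\end{document}
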